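\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\oG}{\overline\Gamma}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Global Strong Solutions to the VMB System in a Bounded Domain]
{Global Strong Solutions to the Vlasov-Maxwell-Boltzmann System in a Bounded Convex Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

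\begin{abstract}
We prove that the Vlasov-Maxwell-Boltzmann (VMB) system is globally well posed near equilibrium in a smooth, bounded, uniformly convex domain with a perfectly conducting wall. The particles obey either the in-flow or the diffuse reflection condition. All cutoff soft and hard potentials are allowed, and there is no external field. The equilibrium is the self-consistent Maxwellian state with a small positive net charge, and solutions converge to it at a polynomial rate which can be prescribed in advance. The proof rests on a regularity theory of high order for the cutoff equation in a domain. It uses vector fields that are tangent to the grazing set and act on the collision operator by a Leibniz rule.
\end{abstract}

\maketitle

\section{Introduction}

A dilute gas of charged particles, moving in a uniform background of the opposite charge and in its own electromagnetic field, is described by the Vlasov-Maxwell-Boltzmann (VMB) system
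\begin{equation}\label{vmb}
\begin{gathered}
\partial_tF+v\cdot\nabla_xF+(\mathbf E+v\times B)\cdot\nabla_vF=Q(F,F),\\
\partial_t\mathbf E-\curl B=-\int_{\R^3}vF\dd v,\quad \partial_tB+\curl\mathbf E=0,\quad
\dv\mathbf E=\int_{\R^3}F\dd v-1,\quad \dv B=0 .
\end{gathered}
\end{equation}
The collision operator is
\[
Q(F_1,F_2)=\int_{\R^3\times\mathbb S^2}|v-v_*|^\gamma\,b_0\Big(\frac{|(v-v_*)\cdot\omega|}{|v-v_*|}\Big)
\big[F_1(v_*')F_2(v')-F_1(v_*)F_2(v)\big]\dd v_*\dd\omega ,
\]
with $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$. We treat the whole cutoff range,
\begin{equation}\label{kernel}
-3<\gamma\le1,\qquad 0<b_0(z)\le Cz\quad(0<z\le1).
\end{equation}

The gas fills a bounded domain $\Omega\subset\R^3$ with outward normal $n$. The wall is a perfect conductor:
\[
\mathbf E\times n=0,\qquad B\cdot n=0\qquad\text{on }\partial\Omega .
\]
Let $\gamma_+$, $\gamma_-$ and $\gamma_0$ be the parts of $\partial\Omega\times\R^3$ where $v\cdot n$ is positive, negative and zero, and let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. On $\gamma_-$ we either prescribe $F$ (in-flow), or require $F=\sqrt{2\pi}\,\mu\int_{v_*\cdot n>0}F\,v_*\cdot n\dd v_*$ (diffuse reflection).

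For small $\kappa>0$ the system has the steady state $(F,\mathbf E,B)=(M,E_\kappa,0)$, where
\begin{equation}\label{equil}
M=\varrho(x)\mu(v),\quad \varrho=(1+\kappa)e^{-\phi},\quad E_\kappa=-\nabla\phi,\quad
-\Delta\phi=\varrho-1,\quad \phi|_{\partial\Omega}=0 .
\end{equation}
Its net charge $\int_\Omega(\varrho-1)$ is comparable to $\kappa$, and every small positive net charge arises in this way (Lemma \ref{L:eq}). Write $F=M+\sqrt Mf$ and $\mathbf E=E_\kappa+E$, and put
\[
u=(E,B),\quad U=(f,u),\quad G=E+v\times B,\quad
\cT_0=\partial_t+v\cdot\nabla_x+E_\kappa\cdot\nabla_v,\quad \cT=\cT_u=\cT_0+G\cdot\nabla_v .
\]
The problem becomes
\begin{gather}
\cT f+\varrho Lf=E\cdot v\sqrt M+N,\qquad N=\tfrac12E\cdot vf+\sqrt\varrho\,\Gamma(f,f),\label{kin}\\
\partial_tE-\curl B=-J_f,\quad \partial_tB+\curl E=0,\quad \dv E=\rho_f,\quad \dv B=0,\label{max}\\
f=\theta\sqrt\mu\,\Pi f+g\ \text{ on }\gamma_-,\qquad E\times n=0,\ \ B\cdot n=0\ \text{ on }\partial\Omega .\label{bc}
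\end{gather}
Here $(\rho_f,J_f)=\int(1,v)\sqrt Mf\dd v$ and $\Pi f=\sqrt{2\pi}\int_{v\cdot n>0}f\sqrt\mu\,v\cdot n\dd v$. In-flow is the case $\theta=0$, and diffuse reflection is the case $\theta=1$, $g=0$. As usual, $\Gamma(h_1,h_2)=\mu^{-1/2}Q(\sqrt\mu h_1,\sqrt\mu h_2)$ and
\[
Lf=-\Gamma(\sqrt\mu,f)-\Gamma(f,\sqrt\mu)=\nu f-Kf,\qquad \nu(v)\sim\jv^\gamma,\qquad \jv=(1+|v|^2)^{1/2}.
\]

Without boundaries, global solutions of the VMB system near a Maxwellian were constructed by Guo \cite{Guo03} on the torus and by Strain \cite{Strain} in $\R^3$. Very soft potentials are treated in \cite{DLYZ}, and the weak dissipation of the one-species model is studied in \cite{Duan}. These works use Sobolev norms of high order, which are not available in a domain because derivatives are singular on $\gamma_0$ \cite{GKTT}.

For the electrostatic approximation, the Vlasov-Poisson-Boltzmann system, a weighted first derivative together with Guo's $L^2$--$L^\infty$ method \cite{Guo10} is enough. In this way Cao, Kim and Lee \cite{CKL} obtained global solutions for hard spheres in convex domains with diffuse reflection. Li and Wang \cite{LW} considered soft potentials with in-flow, on any finite time interval, with a smallness condition depending on the interval. Chen and Jin \cite{CJ} recently constructed stable steady states for hard spheres with in-flow and an external potential. All these arguments use the fact that the Poisson field is one derivative smoother than the density. Maxwell's equations offer no such elliptic gain.

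Much less is known for the full field. Guo constructed weak solutions of the Vlasov-Maxwell system in a conducting vessel \cite{Guo93}, and showed that the wall can create singularities, depending on the sign of the normal force \cite{Guo95}. In a half-space, with gravity pulling the particles to the wall, Cao and Kim \cite{CK} proved local well-posedness of the collisionless relativistic system, and Jang and Kim \cite{JK} studied its long-time dynamics. In a bounded conducting vessel, well-posedness was obtained in \cite{DGOY,DGY} for the relativistic Vlasov-Maxwell-Landau system with specular reflection. That theory depends on the smoothing effect of the Landau operator, which the cutoff Boltzmann operator lacks. To our knowledge, no well-posedness theorem for \eqref{vmb} in a bounded three-dimensional domain was known, even locally in time.

To state our result, let $U_i=(f_i,E_i,B_i)$ be the value of $\partial_t^iU$ at $t=0$, computed from the initial datum $U_0=(f_0,u_0)$ by means of the evolution equations. We call the data \emph{compatible to order $m$} if $\dv E_0=\rho_{f_0}$, $\dv B_0=0$, and $U_i$ satisfies \eqref{bc} with boundary datum $\partial_t^ig(0)$ for every $i\le m$. The last requirement holds, for example, if $U_0$ vanishes near $\partial\Omega$ and $g$ vanishes near $t=0$. We regard $g$ as a function on $[0,\infty)\times\overline\Omega\times\R^3$. By a \emph{solution} we mean a pair $U$ such that $\jv^3f$ is continuous in time with values in $L^\infty$, $u$ is Lipschitz on $[0,T]\times\overline\Omega$ for each $T$, \eqref{kin} holds along almost every characteristic, and \eqref{max}, \eqref{bc} hold.

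\begin{theorem}\label{main}
Let $\Omega$ be a bounded $C^\infty$ convex domain whose boundary has positive principal curvatures. Assume \eqref{kernel}, let $r\ge4$ be an integer, and put $m=110r$. There is $\kappa_0>0$ such that, for each $\kappa\in(0,\kappa_0]$, the following holds with some $\eps_0,C_\kappa>0$.

Let $\theta\in\{0,1\}$. If $\theta=1$, assume that $g=0$ and $\int_\Omega\rho_{f_0}=0$. Let the data be compatible to order $m$, with
\[
\eps:=\sum_{|\alpha|\le3m}\Big(\|\jv^{5m}\partial_{x,v}^\alpha f_0\|_\infty+\|\partial_x^\alpha u_0\|_\infty
+\sup_{t\ge0}(1+t)^{2r}\|\jv^{5m}\partial^\alpha_{t,x,v}g(t)\|_\infty\Big)\le\eps_0 .
\]
Then \eqref{kin}--\eqref{bc} has a unique solution on $[0,\infty)$ with $U(0)=U_0$, and
\begin{equation}\label{decay}
\|\jv^3(f,\partial_tf,\nabla_vf)(t)\|_{L^\infty(\Omega\times\R^3)}+\|(E,B)(t)\|_{W^{1,\infty}(\Omega)}\le C_\kappa\,\eps\,(1+t)^{1-r}.
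\end{equation}
The norm $\cN_m$ of order $m$, defined in \eqref{Nk}, is at most $C_\kappa\eps$ for all time. If $F(0)\ge0$ and, when $\theta=0$, the prescribed incoming distribution is nonnegative, then $F\ge0$.
\end{theorem}

\begin{remark}
The net charge makes the plasma's own field point outward on the wall. It thus supplies the sign that is imposed through an external force in \cite{Cao,CK,CJ}. By Gauss's law this sign is impossible for a globally neutral plasma, and we make no claim about $\kappa=0$. For diffuse reflection the charge is conserved, so the condition $\int\rho_{f_0}=0$ only selects the equilibrium.
\end{remark}

We now describe the ideas of the proof.

$\bullet$ The energy identity controls the field without loss of derivatives, and $\partial_t$ preserves the boundary conditions. As in \cite{DGY}, we therefore propagate many time derivatives and recover space derivatives of $u$ from div--curl estimates. The obstacle is the term $\partial_tG\cdot\nabla_v\partial_t^{m-1}f$. It requires mixed derivatives of $f$ of order $m$, and we have no hypoellipticity to provide them.

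$\bullet$ We introduce a module of vector fields tangent to the wall and to $\gamma_0$, in the spirit of the conormal spaces of fluid mechanics \cite{MR}. It is built on a version $\beta$ of the kinetic distance of \cite{Guo95,GKTT,Cao}. The module has two systems of generators. The first has good commutators with the transport operator. The second consists of infinitesimal translations, rotations and dilations of velocity space, with $x$-dependent coefficients, and so passes through the collision integral. No singular weight is ever integrated against the collision kernel.

$\bullet$ The commutators are singular like $\beta^{-1}$. They are absorbed by one bounded function which decreases rapidly along trajectories near the wall. The same function damps large velocities for every $\gamma$, an effect of bounded domains that was exploited in \cite{DD}. For diffuse reflection we also use a variant of the field $t\nabla_x+\nabla_v$ that underlies the mixture lemma \cite{LY}. Together with velocity averaging, this shows that all derivatives of order $k$ are bounded by time derivatives of order at most $k$, uniformly in time (Proposition \ref{P:time}).

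Section 2 contains the vector fields and the collision estimates. The a priori estimates are proved in Section 3. Section 4 gives local existence, uniqueness and positivity, and Section 5 completes the proof of Theorem \ref{main}.

The constants $c,C$ depend only on $\Omega$, the collision kernel and $m$. \emph{They do not depend on $\kappa$.} The constants $C_\kappa$, and those implicit in $\lesssim$, may also depend on $\kappa$. No constant depends on time. We write $\|\cdot\|$ for the $L^2$ norm at a fixed time.

\section{Preliminary}

By uniform convexity there is $d\in C^\infty(\overline\Omega)$, positive in $\Omega$, such that $d=0$ and $\nabla d\ne0$ on $\partial\Omega$, and $\nabla^2d\le-c\,\mathrm{Id}$ on $\overline\Omega$.

\begin{lemma}\label{L:eq}
For small $\kappa>0$, problem \eqref{equil} has a smooth solution. The field $E_\kappa/\kappa$ is bounded in each $C^k(\overline\Omega)$ uniformly in $\kappa$, and $E_\kappa\cdot\nabla d\le-c\kappa+C\kappa d$.
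\end{lemma}

\begin{proof}
The implicit function theorem and Schauder estimates give a continuous family $\phi=\kappa\phi_1+O(\kappa^2)$ in each $C^k$, where $-\Delta\phi_1+\phi_1=1$ and $\phi_1|_{\partial\Omega}=0$. Hopf's lemma gives $-\partial_n\phi_1\ge c$. Hence $E_\kappa\cdot n\ge c\kappa$ on the wall, which implies the last assertion. Note also that the net charge equals $\int_{\partial\Omega}E_\kappa\cdot n$.
\end{proof}

Set
\[
\sigma=(\kappa+|v|^2)^{1/2},\qquad y=\frac{v\cdot\nabla d}{\sigma},\qquad \beta=(d+y^2)^{1/2},\qquad
p=\arctan\frac{y}{\sqrt d},\qquad \Lambda=1+\frac{\sigma}{\sqrt d}.
\]
Fix $\varpi\in C^\infty(\overline\Omega)$ equal to $|\nabla d|^{-2}$ near the wall. For a smooth field $\tau(x)$ tangent to $\partial\Omega$, let
\[
H_\tau=\tau\cdot\nabla_x+\varpi\big[(v\cdot\nabla d)\xi-(v\cdot\xi)\nabla d\big]\cdot\nabla_v,\qquad \xi=(\nabla^2d)\tau .
\]
The velocity part of $H_\tau$ is an infinitesimal rotation, and
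\begin{equation}\label{Htau}
H_\tau(v\cdot\nabla d)=\varpi(\xi\cdot\nabla d)(v\cdot\nabla d)+(1-\varpi|\nabla d|^2)\,\xi\cdot v .
\end{equation}
In particular $H_\tau(v\cdot n)=0$ on the wall, so that
\begin{equation}\label{Picomm}
\tau\cdot\nabla_x\Pi f=\Pi H_\tau f,\qquad \tau\cdot\nabla_x\int h\dd v=\int H_\tau h\dd v .
\end{equation}
Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis and $\tau_i=\nabla d\times\mathbf e_i$. We use two lists of fields:
\begin{align*}
W:&\qquad \kappa^{-1/2}\partial_t,\quad H_{\tau_i},\quad H_{d\mathbf e_i},\quad \sigma\tau_i\cdot\nabla_v,\quad \sigma\beta\,\partial_{v_i};\\
Z:&\qquad \kappa^{-1/2}\partial_t,\quad H_{\tau_i},\quad H_{d\mathbf e_i},\quad v\cdot\nabla_v,\quad \tau_i\cdot\nabla_v,\quad \sqrt d\,\partial_{v_i}.
\end{align*}
Words of length $|I|$ in these fields are written $W^I$ and $Z^I$. Let $w(I)$ be the number of letters of $Z^I$ that are of the last two types. Put
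\[
|h|_j=\sum_{|I|\le j}|W^Ih|,\qquad |h|_{-1}=0 .
\]
This pointwise quantity also makes sense for functions of $(t,x)$ and for functions on the wall.

\begin{lemma}\label{L:fields}
For $|I|=j\le m$,
\begin{gather}
|[\cT_0,W^I]h|\le C\big(\sigma\beta^{-1}|h|_j+|\cT_0h|_{j-1}\big),\label{comm}\\
|[\nabla_v,W^I]h|+|\nabla_vh|_{j-1}\le C(\sigma\beta)^{-1}|h|_j,\label{commv}\\
c|h|_j\le\sum_{|I'|\le j}\sigma^{w(I')}|Z^{I'}h|\le C|h|_j .\label{equiv}
\end{gather}
\end{lemma}

\begin{proof}
Let $\cS$ be the algebra of polynomials in $v/\sigma$, $\sqrt\kappa/\sigma$, $\beta$ and $y/\beta$ whose coefficients are smooth on $\overline\Omega$, uniformly in $\kappa$. Its elements are bounded, $y\in\beta\cS$, and $d=\beta^2-y^2\in\beta^2\cS$. Let $\mathcal W$ be the $\cS$-module of vector fields $X$ in $(t,x,v)$ such that
\[
\sqrt\kappa\,Xt\in\cS,\qquad Xx_i\in\cS,\qquad Xv_i\in\sigma\cS,\qquad X(v\cdot\nabla d)\in\sigma\beta\cS,\qquad Xd\in\beta^2\cS .
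\]
Let $\mathcal V\subset\mathcal W$ be defined by the stronger condition $Xd\in d\cS$. For $X\in\mathcal W$ we find successively
\[
X\sigma\in\sigma\cS,\qquad Xy\in\beta\cS,\qquad X\beta\in\beta\cS,\qquad X\cS\subset\cS .
\]
Hence $\mathcal W$ and $\mathcal V$ are closed under commutators.

The fields $W$ belong to $\mathcal V$ by \eqref{Htau}. To see that they generate it, use the identity
\[
\xi=\varpi\,\nabla d\times(\xi\times\nabla d)+\varpi(\xi\cdot\nabla d)\nabla d+(1-\varpi|\nabla d|^2)\xi\qquad(\xi\in\R^3).
\]
Applied to the $x$-component of $X\in\mathcal V$, it shows that this component is an $\cS$-combination of the $\tau_i$ and $d\mathbf e_i$. After subtracting the corresponding $H_\tau$ and a multiple of $\partial_t$, we are left with $\xi\cdot\nabla_v$, where $\xi_i\in\sigma\cS$ and $\xi\cdot\nabla d\in\sigma\beta\cS$. By the same identity, this is a combination of the $\sigma\tau_i\cdot\nabla_v$ and $\sigma\beta\partial_{v_i}$. Estimate \eqref{commv} follows on writing $\nabla_v=(\sigma\beta)^{-1}\sigma\beta\nabla_v$.

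Next let $P=\beta\sigma^{-1}\cT_0$. The components of $E_\kappa$ lie in $\sigma^2\cS$ by Lemma \ref{L:eq}, and
\[
Pd=\beta y,\qquad P(v\cdot\nabla d)=\beta\sigma^{-1}(v\cdot\nabla^2d\,v+E_\kappa\cdot\nabla d).
\]
Thus $P\in\mathcal W$. If $X\in\mathcal W$ and $Xd=a\beta^2$, then $(X-a\beta^{-1}yP)d=ad$. Therefore $\mathcal W=\mathcal V+\cS P$, and
\[
[W,\cT_0]=[W,\sigma\beta^{-1}P]\in\sigma\beta^{-1}\mathcal W=\sigma\beta^{-1}\mathcal V+\cS\cT_0 .
\]
Induction on $|I|$ gives \eqref{comm}.

Finally let $\cS'$ be the algebra generated by $\cS$ and $\sqrt d/\beta$. It is preserved by $\mathcal V$. The fields $\sigma^{w}Z$ and the fields $W$ generate the same $\cS'$-module. Indeed, $v\cdot\nabla_v\in\mathcal V$, $\sigma\sqrt d\,\partial_{v_i}=(\sqrt d/\beta)\sigma\beta\partial_{v_i}$, and conversely
\[
\sigma\beta\,\mathbf e_i=\frac y\beta\,\sigma y\,\mathbf e_i+\frac{\sqrt d}\beta\,\sigma\sqrt d\,\mathbf e_i,\qquad
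\sigma y\,\mathbf e_i=(\partial_id)\,v+\nabla d\times(\mathbf e_i\times v).
\]
This module preserves $\sigma^a\cS'$ for every integer $a$, so \eqref{equiv} follows by induction.
\end{proof}

\begin{lemma}\label{L:escape}
There is $c_0>0$ such that, if $|u|\le c_0\kappa$, then $\cT^2d<0$ on the wall and
\[
|\cT\jv|\le C\kappa,\qquad |\cT\beta|\le C\sigma,\qquad
-C\frac{\sigma}{\sqrt d}\le\cT p\le-c\frac\sigma{\sqrt d}+C\sqrt\kappa .
\]
\end{lemma}

\begin{proof}
We have $|G|\le2c_0\sigma^2$ and $\cT d=\sigma y$. By the concavity of $d$ and Lemma \ref{L:eq},
\[
\cT^2d=v\cdot\nabla^2d\,v+(E_\kappa+G)\cdot\nabla d\le-c\sigma^2+C\kappa d .
\]
Since $G\cdot v=E\cdot v$, we have $|\cT\sigma|+|\cT\jv|\le C\kappa$. Hence $-C\sigma\le\cT y\le-c\sigma+C\sqrt\kappa\,\beta$, which gives the bound for $\cT\beta$. The bounds for $\cT p$ follow from
\[
\cT p=\frac{d\,\cT y-\frac12\sigma y^2}{\sqrt d\,\beta^2}.\qedhere
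\]
\end{proof}

We turn to the collision operator. Let $\mathbf P$ be the $L^2_v$-projection onto the span of $\sqrt\mu$, $v_i\sqrt\mu$ and $|v|^2\sqrt\mu$. Under \eqref{kernel}, $K$ and its gain part $K_2$ are compact on $L^2(\R^3)$, and $(Lh,h)_{L^2_v}\ge c\|\nu^{1/2}(\mathbf I-\mathbf P)h\|^2_{L^2_v}$; see \cite{Glassey,Guo03s,LS}. Also $|\nabla^j\nu|\le C\jv^{\gamma-j}$, since $\nu$ is the convolution of $|v|^\gamma$ with a Gaussian. In particular $|\varrho\nu|_m\le C\jv$. Define
\[
\oG(h_1,h_2)=\int|v-v_*|^\gamma b_0\,\mu^{1/4}(v_*)\big(|h_1(v_*')h_2(v')|+|h_1(v_*)h_2(v)|\big)\dd v_*\dd\omega .
\]

\begin{lemma}\label{L:coll}
For $l\ge0$ and $j\le m$,
\begin{equation}\label{leib}
\jv^l|\Gamma(h_1,h_2)|_j\lesssim\sum_{a+b\le j}\Big\{\oG\big(\jv^{l+b}|h_1|_a,|h_2|_b\big)+\oG\big(|h_1|_a,\jv^{l+a}|h_2|_b\big)\Big\},
\end{equation}
and the same holds for the gain and loss parts separately. Moreover,
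\begin{equation}\label{Gbar}
\begin{gathered}
\|\oG(h_1,h_2)\|_{L^\infty_v}\le C\|\jv h_1\|_{L^\infty_v}\|\jv h_2\|_{L^\infty_v},\\
\|\oG(h_1,h_2)\|_{L^2_v}+\|\oG(h_2,h_1)\|_{L^2_v}\le C\|\jv^3h_1\|_{L^\infty_v}\|\jv h_2\|_{L^2_v}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The gain part of $\Gamma$ is $\Gamma_{\sqrt\mu}$, where $\Gamma_\chi(h_1,h_2)=\int|v-v_*|^\gamma b_0\,\chi(v_*)h_1(v_*')h_2(v')\dd v_*\dd\omega$. This trilinear expression is local in $(t,x)$. It commutes with translations and rotations of velocity space and is homogeneous under dilations. Hence, for every field in the list $Z$,
\begin{equation}\label{Zleib}
Z\Gamma_\chi(h_1,h_2)=\Gamma_{Z\chi}(h_1,h_2)+\Gamma_\chi(Zh_1,h_2)+\Gamma_\chi(h_1,Zh_2)+c_Z\Gamma_\chi(h_1,h_2),
\end{equation}
where $c_Z=3+\gamma$ for $Z=v\cdot\nabla_v$ and $c_Z=0$ otherwise. The loss part obeys the same rule. Now \eqref{leib} follows from \eqref{equiv}, from $|Z^I\sqrt\mu|\lesssim\mu^{1/4}$, and from $\jv\le\langle v'\rangle+\langle v_*'\rangle$.

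The first bound in \eqref{Gbar} follows from $\jv\le\langle v'\rangle\langle v_*'\rangle$ and $\gamma\le1$. The Cauchy-Schwarz inequality and the change of variables $(v,v_*)\mapsto(v',v_*')$ give
\[
\|\oG(h_1,h_2)\|^2_{L^2_v}\le C\iint|v-v_*|^\gamma\langle v_*\rangle|h_1(v_*)|^2\,\jv|h_2(v)|^2\dd v_*\dd v .
\]
The right-hand side is symmetric in $h_1,h_2$, and $\int|v-v_*|^\gamma\langle v_*\rangle^{-5}\dd v_*\le C\jv$.
\end{proof}

\begin{lemma}\label{L:K}
For $l,\eta>0$ there are finitely many $\psi_i\in C_c^\infty(\R^3)$ such that
\[
\|\jv^lKh\|_{L^2_v}\le\eta\|\jv^{l+1}h\|_{L^2_v}+\sum_i\Big|\int\psi_ih\dd v\Big| .
\]
\end{lemma}

\begin{proof}
It suffices to show that $K_l=\jv^lK\jv^{-l-1}$ is compact on $L^2$. Consider its block from $\{2^i\le\jv<2^{i+1}\}$ to $\{2^j\le\jv<2^{j+1}\}$. Since $K$ is compact, this block is compact, with norm $O(2^{l(j-i)-i})$. Since $K_{4l}$ is bounded by Lemma \ref{L:coll}, the norm is also $O(2^{-3l(j-i)})$. It is therefore $O(2^{-i/2-l|j-i|})$, which is summable.
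\end{proof}

We also use three classical facts.

(F1) \emph{Velocity averaging} \cite{DL}. If $h\in L^2(\R^7)$, $(\partial_t+v\cdot\nabla_x)h\in L^2_{t,x}H^{-1}_v$ and $\psi\in C_c^\infty(\R^3)$, then $\int h\psi\dd v\in H^{1/4}(\R^4)$, with the corresponding bound.

(F2) \emph{Linear transport} \cite{BP}. If $u$ is Lipschitz, the in-flow problem for $\cT+\varrho\nu$ with $L^2$ data has a unique weak solution. It is given by integration along characteristics and satisfies Green's formula.

(F3) \emph{The div--curl estimate} \cite{ABDG}. If $V,\dv V,\curl V\in L^2(\Omega)$, and either $V\times n=0$ or $V\cdot n=0$ on the wall, then $\|V\|_{H^1}\le C(\|\dv V\|+\|\curl V\|)$.

The last estimate extends to higher order:
\begin{equation}\label{divcurl}
\sum_{|I|\le j}\|W^I\nabla V\|\le C\sum_{|I|\le j}\big(\|W^I\dv V\|+\|W^I\curl V\|\big),
\end{equation}
where the words contain only the fields $\tau_i\cdot\nabla$ and $d\partial_{x_i}$. Indeed, regard $V$ as a one-form if $V\times n=0$, and as a vector field if $V\cdot n=0$. The flow of a tangent field $\tau$ preserves the boundary condition, and the Lie derivative of $V$ is $\tau\cdot\nabla V+O(|V|)$. Apply (F3) to difference quotients along these flows and argue by induction on $j$. The commutators with $\dv$ and $\curl$ involve only $V$ and $W^I\nabla V$ with $|I|<j$.

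\section{Some a priori Estimates}

It is convenient to replace the initial condition by a force acting in the past. For $t\le0$ set
\[
U(t)=\chi(t)\sum_{i\le m}\frac{t^i}{i!}U_i,\qquad g(t)=\chi(t)\sum_{i\le m}\frac{t^i}{i!}\partial_t^ig(0),
\]
where $\chi$ is smooth, equals $1$ near $0$, and vanishes for $t\le-1$. By compatibility and the formal continuity equation $\partial_t\rho_f+\dv J_f=0$, this function satisfies \eqref{bc} and both divergence constraints. If $\theta=1$, it also satisfies $\int_\Omega\rho_f=0$. It solves the evolution equations for $f,E,B$ up to errors $R=(R_f,R_E,R_B)$ which are $O(t^m)$ at $t=0$.

We extend $R$ by zero to $t>0$ and, from now on, add it to the right-hand sides of these equations. All functions are then defined on a half-line $(-\infty,T]$ and vanish for $t\le-1$. Each step $U_i\mapsto U_{i+1}$ costs one derivative and one power of $\jv$. Hence all the norms of $R$, $g$ and $\nabla_{t,x,v}g$ that occur below are $\lesssim\eps(t)$, where
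\[
\eps(t)=\eps\,(1+t_+)^{-2r},\qquad t_+=\max(t,0).
\]

Let $\lambda>0$ be a small number, independent of $\kappa$, which is fixed in the proof of Proposition \ref{P:tr}. We write $\|h\|_t$ and $\|h\|_{\infty,t}$ for the $L^2$ and $L^\infty$ norms of $e^{\lambda(s-t)}h(s)$, taken over $s\le t$ and over all other variables of $h$. On $\gamma_+$ we use the measure $\mathrm dS_x\dd v$. With $l_j=2(m-j)+3$, define
\begin{align*}
X_j(f)&=\sup_{s\le t}e^{\lambda(s-t)}\big\|\jv^{l_j}|f|_j(s)\big\|
+\big\|\jv^{l_j+\frac12}(\Lambda/\beta)^{\frac12}|f|_j\big\|_t+\big\|\sigma^{\frac12}|f|_j\big|_{\gamma_+}\big\|_t,\\
Y_j(u)&=\big\||u|_j\big\|_t+\big\||\nabla_xu|_{j-1}\big\|_t,\qquad
[q]_j=\big\||q|_j\big\|_t\quad\text{for $q(s,x)$ on the wall},\\
P_k(f)&=\sum_{j\le k-4}\big\|\jv^{l_{j+4}+1}|f|_j\big\|_{\infty,t},\qquad
P_k'(f)=\sum_{j\le k-4}\big\|\jv^{l_{j+4}}|\nabla_vf|_{j-1}\big\|_{\infty,t}.
\end{align*}
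Quantities with index $-1$ are zero. Throughout this section $24\le k\le m$, and
\begin{equation}\label{Nk}
\cN_k(U)=\sum_{j\le k}\big(Y_j(u)+[\Pi f]_j+X_j(f)\big)+P_k(f)+P_k'(f),\qquad
A_k(U)=\sum_{i\le k}\|\partial_t^iU\|_t .
\end{equation}
The definition of $A_k$ is also used for $k<24$. All these quantities depend on $t$, which we display when needed. Note that
\begin{equation}\label{Xlow}
\big\|\jv^{l_j+1}(\beta^{-1}+d^{-1/4})|f|_j\big\|_t\lesssim X_j(f).
\end{equation}

\begin{lemma}\label{L:sob}
We have $\||u|_{k-3}\|_{\infty,t}\lesssim Y_k(u)$ and $\|\jv^{l_{j+4}+1}\sqrt d\,|f|_j\|_{\infty,t}\lesssim X_{j+4}(f)$. For a vector field $V$ on $\Omega$ we have, pointwise,
\begin{equation}\label{lip}
|\nabla V|\le C(|V|_1+|\dv V|+|\curl V|).
\end{equation}
\end{lemma}

\begin{proof}
Away from the wall the first two bounds are the usual Sobolev inequalities. Near the wall use coordinates $(x',d)$. The first bound follows from $H^1_dH^2_{t,x'}\subset L^\infty$.

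For the second, let $(w_1,w_2,w_3)$ be the components of $v$ in a smooth orthonormal frame whose third vector is parallel to $\nabla d$. The fields $\partial_t$, $\partial_{x'}$, $d\partial_d$, $\partial_{w_1}$, $\partial_{w_2}$ and $\sqrt d\,\partial_{w_3}$ are locally $\cS'$-combinations of the $W$, up to powers of $\kappa$. At a point with $d=d_0$, apply the embedding $H^4\subset L^\infty$ in dimension seven on a box with sides comparable to $d_0$ in $d$, to $\sqrt{d_0}$ in $w_3$, and to $1$ in the other variables. This bounds $|f|_j$ by $d_0^{-3/4}$ times the $L^2$ norm of $|f|_{j+4}$ on the box. Now use \eqref{Xlow}.

Finally, the normal derivative of $V$ is determined by its tangential derivatives, its divergence and its curl.
\end{proof}

\begin{lemma}\label{L:pt}
There are $\eta,C_*>0$, independent of $\kappa$, such that the following holds for small $\kappa$. Suppose that $|u|_{k-3}\le c_0\kappa$ and $(\cT+\varrho\nu)f=S$. For $j\le k$, $0\le l\le5m$ and $a\in\{0,1,2\}$, put
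\[
\mathcal H^2=\sum_{|I|\le j}\eta^{2|I|}|W^If|^2,\qquad \Theta=\jv^{2l}\beta^{-a}e^{C_*p}.
\]
Let $\mathcal G_j=\jv|u|_k|\nabla_vf|_2$ if $j\ge k-2$, and $\mathcal G_j=0$ otherwise. Then
\begin{equation}\label{pt}
\cT(\Theta\mathcal H^2)+c\Lambda\Theta\mathcal H^2\le C\Theta\mathcal H\,(|S|_j+\mathcal G_j).
\end{equation}
\end{lemma}

\begin{proof}
Apply $W^I$ with $|I|=i\le j$ to the equation. Use \eqref{comm} with $\cT_0f=S-\varrho\nu f-G\cdot\nabla_vf$. By \eqref{commv}, the error terms involving $G$ in which at most $k-3$ derivatives fall on $u$ are bounded by
\[
C\kappa\jv(\sigma\beta)^{-1}|f|_i\le C\sigma\beta^{-1}|f|_i .
\]
The other terms involving $G$ are bounded by $C\mathcal G_j$. Thus
\begin{equation}\label{WI}
|(\cT+\varrho\nu)W^If|\le C\big(\sigma\beta^{-1}|f|_i+\jv|f|_{i-1}+|S|_j+\mathcal G_j\big).
\end{equation}
Multiply by $\eta^{2i}\Theta|W^If|$ and sum. By Lemma \ref{L:escape},
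\[
\cT(\Theta\mathcal H^2)\le\Big(-2\varrho\nu-cC_*\frac\sigma{\sqrt d}+CC_*\sqrt\kappa+C\frac\sigma\beta+C\eta\jv\Big)\Theta\mathcal H^2
+C\Theta\mathcal H(|S|_j+\mathcal G_j),
\]
with $c,C$ independent of $\eta\le1$ and $C_*\ge1$. We have $\beta\ge\sqrt d$. Distinguishing $|v|\le1$ from $|v|\ge1$, we also have $\varrho\nu+\sigma/\sqrt d\ge c(\jv+\Lambda)$. Choose $C_*$ large, then $\eta$ and $\kappa$ small.
\end{proof}

\begin{proposition}\label{P:tr}
Let $\kappa$ be small, and let $\delta$ be small depending on $\kappa$. Let $u$ be Lipschitz with $\sup_{s\le t}Y_k(u;s)\le\delta$, and let
\[
(\cT+\varrho\nu)f=S,\qquad f=q(t,x)\sqrt\mu+g\ \text{ on }\gamma_- .
\]
Assume that the following quantities are finite:
\[
\mathcal P(t)=\sum_{j\le k-4}\big\|\jv^{l_{j+4}}|S|_j\big\|_{\infty,t}+[q]_k+\eps(t),\qquad
\Sigma_j=\big\|\jv^{l_j}|S|_j\big\|_t+Y_k(u)\sup_{s\le t}\mathcal P(s)+\eps(t)\quad(j\le k).
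\]
Then, for $j\le k$,
\begin{gather}
P_k(f)\lesssim\sum_{i\le k-4}\big\|\jv^{l_{i+4}}\sqrt d\,|S|_i\big\|_{\infty,t}+[q]_k+\eps(t),\qquad P_k'(f)\lesssim\mathcal P(t),\label{tP}\\
X_j(f)\le C[q]_j+C_\kappa\Sigma_j,\label{tX}\\
[\Pi f]_j\le\tfrac12[q]_j+C_\kappa\big(X_{j-1}(f)+[q]_{j-1}+\|\partial_t^jf\|_t+\Sigma_j\big).\label{tPi}
\end{gather}
\end{proposition}

\begin{proof}
Replacing $f$ by $f-g$ changes $S$ by a term that is accounted for by $\eps$. So let $g=0$. By Lemma \ref{L:sob}, Lemma \ref{L:pt} applies. Extend $q$ to $\Omega$, constant along normals and cut off away from the wall. Then $h=f-q\sqrt\mu$ vanishes on $\gamma_-$ and has the source $S'=S-(\cT+\varrho\nu)(q\sqrt\mu)$. By the Sobolev inequality on $\R\times\partial\Omega$,
\begin{equation}\label{qsob}
\big\|\mu^{-1/4}\big(|S'-S|_{k-4}+|q\sqrt\mu|_{k-4}+|q\nabla_v\sqrt\mu|_{k-4}\big)\big\|_{\infty,t}\lesssim[q]_k .
\end{equation}

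\emph{Step 1. Reduction to smooth solutions.} Smooth cutoffs to $\{d\ge\iota,\ |v|\le1/\iota\}$ have $W$-derivatives bounded uniformly in $\iota$. By cutting off and mollifying, backward in time, we first approximate $u$ and $q$ by smooth functions. We then approximate $S'$ by smooth functions with compact support in $\Omega\times\R^3$. The approximations converge in the $L^2$ norms of $|\cdot|_j$ and are bounded in the $L^\infty$ norms. Steps 2 and 3 use no other norms of $u$.

Since $\cT^2d<0$ on the wall, trajectories through the support of $S'$ meet the wall transversally. So the approximate $h$ is smooth, has bounded velocity support, and vanishes near $\gamma_-\cup\gamma_0$. The right-hand sides of \eqref{tP} and \eqref{tX} involve only the data. These estimates therefore pass to the weak limit, which is $f$ by (F2).

\emph{Step 2. Proof of \eqref{tP}.} Apply \eqref{pt} to $h$, with $j\le k-4$ and $l=l_{j+4}+1$. Here $\mathcal G_j=0$. If $\lambda$ is small, then $\Phi=e^{\lambda(s-t)}\Theta^{1/2}\mathcal H$ satisfies
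\[
\cT\Phi+c\Lambda\Phi\le C\Lambda\,\big\|\Lambda^{-1}\Theta^{1/2}|S'|_j\big\|_{\infty,t}.
\]
It vanishes where a trajectory enters $\Omega$, and at time $-1$. Hence $\Phi\le C\|\Lambda^{-1}\Theta^{1/2}|S'|_j\|_{\infty,t}$, and so
\[
\big\|\jv^l\beta^{-a/2}|h|_j\big\|_{\infty,t}\lesssim\big\|\jv^{l-1}\sqrt d\,\beta^{-a/2}|S'|_j\big\|_{\infty,t}.
\]
In view of \eqref{qsob}, the case $a=0$ is the bound for $P_k$. The case $a=2$, together with \eqref{commv} and $\sqrt d\le\beta$, gives the bound for $P_k'$. Since $l_{k-2}+3\le l_7$, the latter implies
\begin{equation}\label{Gj}
\|\jv^{l_j}\mathcal G_j\|_t\lesssim\big\||u|_k\big\|_t\,\sup_{s\le t}\mathcal P(s).
\end{equation}

\emph{Step 3. Proof of \eqref{tX}.} Take $a=1$ and $l=l_j+\frac12$ in \eqref{pt}, multiply by $e^{2\lambda(s-t)}$ and integrate. This is legitimate because $\cT$ is divergence free, $|\cT\Theta|\le C\Lambda\Theta$, and $\Lambda\Theta$ is integrable near $\gamma_0$. On the wall $\beta=|y|$, so $\Theta|v\cdot n|$ is comparable to $\jv^{2l}\sigma$, uniformly in $\kappa$. The incoming term is thus at most $C[q]_j^2$. The source is handled by Young's inequality, the bound $\Theta/\Lambda\lesssim\jv^{2l_j}$, and \eqref{Gj}.

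\emph{Step 4. Proof of \eqref{tPi}.} We now work with $f$ itself, whose regularity is known. By \eqref{Picomm} we have to bound $\Pi W^If$ for words of length $j$ in $\kappa^{-1/2}\partial_t$ and the $H_{\tau_i}$. Shorter words contribute at most $CX_{j-1}(f)$.

Let $t_{\rm b}(x,v)$ and $t_{\rm f}(x,v)$ be the backward and forward exit times of the straight line through $(x,v)$. Let $\zeta$ be a product of smooth cutoffs which restrict $|v|$ to a compact subset of $(0,\infty)$ and the chord length $|v|(t_{\rm b}+t_{\rm f})$ to values bounded below. Then $v\cdot\nabla_x\zeta=0$, and $t_{\rm b},t_{\rm f}$ are smooth near $\operatorname{supp}\zeta$. Given $\iota>0$, the Cauchy-Schwarz inequality and $\sigma\ge|v|$ allow us to choose $\zeta$, independently of $\kappa$, so that
\begin{equation}\label{graz}
\|\Pi((1-\zeta)W^If)\|_t\le\iota X_j(f).
\end{equation}
We require $2\lambda\le\varrho\nu$ on $\operatorname{supp}\zeta$. Below, $C_\zeta$ is independent of $\kappa$.

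On $\operatorname{supp}\zeta$ consider the fields
\[
D_i=\tau_i(x+t_{\rm f}v)\cdot(t_{\rm b}\nabla_x+\nabla_v).
\]
They commute with $v\cdot\nabla_x$. On $\gamma_-$ they involve only $v$-derivatives. On $\gamma_+$ they differ from $t_{\rm b}H_{\tau_i}$ by $v$-derivatives. In particular they are tangent to the boundary. Since $\sigma$ and $\beta$ are bounded above and below on $\operatorname{supp}\zeta$, the fields $D_i$ and $\partial_{v_i}$ are combinations of the $W$ there, with coefficients that are smooth uniformly in $\kappa$.

Let $D^I$ be obtained from $W^I$ by replacing each $H_{\tau_i}$ by $D_i$. On $\gamma_+$, the operator $W^I$ is a smooth multiple of $D^I$, plus tangential operators of order $j-1$ and their $v$-derivatives. Integrating by parts in $v$, we get
\begin{equation}\label{byparts}
\|\Pi(\zeta W^If)\|_t\le C_\zeta\big\|\zeta D^If|_{\gamma_+}\big\|_t+C_\zeta X_{j-1}(f).
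\end{equation}
Free transport commutes with $\zeta D^I$. The field $E_\kappa$ and the first $k-3$ derivatives of $u$ are $O(\kappa)$. Therefore
\[
|(\cT+\varrho\nu)(\zeta D^If)|\le C_\zeta\big(\kappa|f|_j+|f|_{j-1}+|S|_j+\mathcal G_j\big)\mathbf 1_{\operatorname{supp}\zeta}.
\]
If $D^I$ contains some $D_i$, then $|\zeta D^If|\le C_\zeta|q|_{j-1}$ on $\gamma_-$, because $D_i$ does not differentiate $q$ there. If $D^I=\kappa^{-j/2}\partial_t^j$, we use $t_{\rm b}\zeta D^If$ instead. This function vanishes on $\gamma_-$, and its equation has an additional term of size $C_\kappa|\partial_t^jf|$. In both cases the plain $L^2$ energy estimate gives
\[
\big\|\zeta D^If|_{\gamma_+}\big\|_t\le C_\zeta\,\kappa X_j(f)+C_\kappa\big(X_{j-1}(f)+[q]_{j-1}+\|\partial_t^jf\|_t+\Sigma_j\big).
\]
Combine this with \eqref{graz}, \eqref{byparts} and \eqref{tX}. The resulting coefficient of $[q]_j$ is $C(\iota+C_\zeta\kappa)$, where $C$ is independent of $\zeta$ and of the small number $\lambda$. Choose $\iota$, then $\zeta$ and $\lambda$, and finally $\kappa$, so that it is at most $\frac12$.
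\end{proof}

This fixes $\lambda$ and $\kappa_0$. From now on $\kappa\in(0,\kappa_0]$ is fixed, and $\delta$ denotes a number that is small depending on $\kappa$.

\begin{remark}\label{R:zero}
For $j=0$ and $g=0$, Steps 3 and 4 involve no derivatives. So \eqref{tX} and \eqref{tPi} hold with $l_0$ replaced by $0$ and $\Sigma_0$ by $\|S\|_t$, provided only that $u$ is Lipschitz and $|u|\le c_0\kappa$. We write $X^\circ$ for $X_0$ with $l_0$ replaced by $0$.
\end{remark}

For $U=(f,u)$ put
\[
S[U]=\varrho Kf+E\cdot v\sqrt M+N+R_f,\qquad
\cK_k(f)=\sum_{|I|\le k}\big\|\jv^{l_{|I|}+w(I)}KZ^If\big\|_t .
\]

\begin{lemma}\label{L:source}
If $\sup_{s\le t}\cN_k(U;s)\le\delta$, then $S=S[U]$ satisfies, for $j\le k$,
\begin{gather}
\big\|\jv^{l_j}|S|_j\big\|_t\lesssim\cK_k(f)+\sum_{i<j}X_i(f)+Y_j(u)+\delta\cN_k(U)+\eps(t),\label{s2}\\
\sum_{i\le k-4}\big\|\jv^{l_{i+4}}\sqrt d\,|S|_i\big\|_{\infty,t}\lesssim\sum_{i\le k}X_i(f)+Y_k(u)+\eps(t),\label{sd}\\
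\sum_{i\le k-4}\big\|\jv^{l_{i+4}}|S|_i\big\|_{\infty,t}\lesssim P_k(f)+Y_k(u)+\eps(t).\label{sinf}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{equiv} and \eqref{Zleib}, the term $\varrho Kf$ produces $\cK_k(f)$ and terms with fewer than $j$ derivatives on $f$. The latter are bounded by \eqref{Gbar}, with the Gaussian in $L^\infty$, because
\begin{equation}\label{wts}
l_j+b\le l_a\qquad\text{whenever }a+b\le j .
\end{equation}
For $\Gamma(f,f)$ we have to bound $\oG(\jv^{l_j+b}|f|_a,|f|_b)$ and its mirror image. If $b\le k-4$, put $|f|_b$ in $L^\infty$ and use \eqref{wts} and \eqref{Xlow}. Otherwise $a\le3$ and $j\ge k-3$. We then put the other factor in $L^\infty$, which is possible since
\[
l_j+b+3\le l_{k-3}+k+3\le l_7+1\qquad(k\ge24).
\]
In both cases the bound is $\delta\cN_k$. For $E\cdot vf$, put $E$ in $L^\infty$ if it carries at most $k-3$ derivatives, and put $f$ in $L^\infty$ otherwise. This proves \eqref{s2}.

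At each $(s,x)$, Lemma \ref{L:coll}, \eqref{wts} and the smallness of $P_k$ and $Y_k$ give
\[
\sum_{i\le k-4}\sup_v\jv^{l_{i+4}}|S|_i\lesssim\sum_{i\le k-4}\sup_v\jv^{l_{i+4}+1}|f|_i+|u|_{k-4}+\eps(s).
\]
This implies \eqref{sinf}. After multiplication by $\sqrt d$ it implies \eqref{sd}, by Lemma \ref{L:sob}.
\end{proof}

The next estimate serves both as an a priori bound and as the basis of the iteration in Section 4. Given $\tilde U=(\tilde f,\tilde u)$, consider the linear problem
\begin{equation}\label{frozen}
\begin{gathered}
(\cT_{\tilde u}+\varrho\nu)f=S[\tilde U],\qquad f=\theta\sqrt\mu\,\Pi\tilde f+g\ \text{ on }\gamma_-,\\
\partial_tE-\curl B=-J_f-\nabla\varphi+R_E,\quad \partial_tB+\curl E=R_B,\quad \dv E=\rho_f,\quad\dv B=0,\\
-\Delta\varphi=\mathfrak m:=\int\sqrt M\big(\varrho\nu+\tfrac12\tilde E\cdot v\big)(\tilde f-f)\dd v,\qquad
\varphi=0,\ \ E\times n=0,\ \ B\cdot n=0\ \text{ on }\partial\Omega .
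\end{gathered}
\end{equation}
For $t\ge0$ the first equation gives $\partial_t\rho_f+\dv J_f=\mathfrak m$. Thus the correction $\nabla\varphi$ makes the evolution preserve Gauss's law. If $U=\tilde U$, then $\varphi=0$ and \eqref{frozen} is the VMB system.

\begin{proposition}\label{P:frozen}
There is a norm $\cN_k^*$, equivalent to $\cN_k$, with the following property. Suppose that $\eps\le\delta$, $\sup_{s\le t}\cN_k(\tilde U;s)\le\delta$, $\tilde u$ is Lipschitz, and $U$ solves \eqref{frozen} with $A_k(U)<\infty$. Then
\begin{equation}\label{LY}
\cN_k^*(U)\le\tfrac34\cN_k^*(\tilde U)+C_\kappa\big(\cK_k(\tilde f)+A_k(U)+\eps(t)\big).
\end{equation}
\end{proposition}

\begin{proof}
A tilde marks the quantities associated with $\tilde U$. Put
\[
\mathfrak b=\cK_k(\tilde f)+A_k(U)+\delta(\cN_k+\tilde\cN_k)+\eps(t).
\]
By \eqref{sinf} we have $\mathcal P(s)\lesssim\delta$, and hence $P_k(f;s)\lesssim\delta$, for $s\le t$. Treating the product $\tilde E(\tilde f-f)$ as in Lemma \ref{L:source}, we get
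\begin{equation}\label{mest}
\big\||\mathfrak m|_j\big\|_t\lesssim X_j+\tilde X_j+\delta\tilde\cN_k\qquad(j\le k).
\end{equation}
Apply \eqref{divcurl} to the time derivatives of $\nabla\varphi$, $E$ and $B$. Each application to $u$ trades one space derivative for one time derivative. By induction on the number of space derivatives, and by \eqref{Picomm},
\[
Y_j\lesssim A_j(U)+X_{j-1}+\tilde X_{j-1}+\delta\tilde\cN_k+\eps(t).
\]
Together with Proposition \ref{P:tr}, this shows that $\cN_k<\infty$. That proposition and Lemma \ref{L:source} also give
\begin{align*}
[\Pi f]_j&\le\tfrac12[\Pi\tilde f]_j+C_\kappa\Big(X_{j-1}+[\Pi\tilde f]_{j-1}+\sum_{i<j}\tilde X_i+\tilde Y_j+\mathfrak b\Big),\\
X_j&\lesssim[\Pi\tilde f]_j+\sum_{i<j}\tilde X_i+\tilde Y_j+\mathfrak b,\\
P_k&\lesssim\sum_{i\le k}\tilde X_i+\tilde Y_k+[\Pi\tilde f]_k+\mathfrak b,\qquad
P_k'\lesssim\tilde P_k+\tilde Y_k+[\Pi\tilde f]_k+\mathfrak b .
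\end{align*}
List the summands of $\cN_k$ in the order $Y_0,[\Pi f]_0,X_0,Y_1,\dots,X_k,P_k,P_k'$, and call them $x_1,x_2,\dots$. We have shown that
\begin{equation}\label{tri}
x_i\le\tfrac12\tilde x_i+C_\kappa\sum_{i'<i}(x_{i'}+\tilde x_{i'})+C_\kappa\mathfrak b .
\end{equation}
Put $\cN_k^*=\sum_i\iota^ix_i$. For small $\iota$ this gives $\cN_k^*\le\frac23\tilde\cN_k^*+C_\kappa\mathfrak b$. For small $\delta$ we obtain \eqref{LY}.
\end{proof}

\begin{proposition}\label{P:time}
Let $U$ solve the VMB system on $(-\infty,T]$, with $\eps+\sup_{t\le T}\cN_k(t)\le\delta$. Then
\[
\cN_k(t)\lesssim A_k(t)+\eps(t)\qquad(t\le T).
\]
\end{proposition}

\begin{proof}
By \eqref{LY} with $\tilde U=U$, it suffices to prove that, for every $\eta>0$,
\[
\cK_k(f)\le\eta\cN_k+C_{\kappa,\eta}\big(\|f\|_t+\eps(t)\big).
\]
By Lemma \ref{L:K}, \eqref{equiv} and \eqref{Xlow}, it is enough to prove the same bound for $\|\int\psi Z^If\dd v\|_t$, where $\psi\in C_c^\infty(\R^3)$ and $|I|\le k$.

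The regions $\{d<\iota\}$ and $\{s>t-\iota\}$ contribute $O(\iota^{1/4}\cN_k)$, by \eqref{Xlow} and by the supremum in the definition of $X_k$. Remove them by a smooth cutoff $\chi(s,x)$, and let
\[
\mathfrak a=\chi e^{\lambda(s-t)}\int\psi Z^If\dd v .
\]
This is a finite sum of averages of functions $W^{I'}f$, $|I'|\le k$, with smooth coefficients that are compactly supported in $\Omega\times\R^3$. By \eqref{WI}, \eqref{Gj} and Lemma \ref{L:source}, we have $\|\cT W^{I'}f\|_t\lesssim\cN_k+\eps(t)$. Since $(\partial_t+v\cdot\nabla_x)h=\cT h-\dv_v((E_\kappa+G)h)$, fact (F1) gives
\[
\|\mathfrak a\|_{H^{1/4}(\R^4)}\le C_{\kappa,\psi,\iota}(\cN_k+\eps(t)).
\]
Integration by parts gives $\|\mathfrak a\|_{H^{-k}(\R^4)}\le C_{\kappa,\psi,\iota}\|f\|_t$. Interpolation between these two bounds finishes the proof.
\end{proof}

\section{Local Existence}

\begin{theorem}\label{T:loc}
There are $\delta_1,t_*,C_1>0$, depending on $\kappa$, with the following property. Let $U$ solve the VMB system on $(-\infty,T]$, $T\ge0$, and suppose that
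\[
\delta_T:=\eps+\sup_{t\le T}\cN_m(t)\le\delta_1 .
\]
Then $U$ extends to a solution on $(-\infty,T+t_*]$ with $\cN_m\le C_1\delta_T$. On $[0,T+t_*]$ it is the only solution with the given data. If the data are nonnegative as in Theorem \ref{main}, then $F\ge0$ there.
\end{theorem}

\begin{proof}
\emph{Step 1. Uniform bounds.} Extend $U$ beyond $T$ by a reflection in time of order $m+1$, followed by a cutoff. The extension $U^0$ has Lipschitz fields and satisfies $\cN_m\lesssim\delta_T$. Given $\tilde U=U^\ell$, define $U^{\ell+1}$ by \eqref{frozen}. More precisely, we first solve for $f$, and then solve the evolution equations for $u$ by the unitary Maxwell group. By uniqueness for these linear problems, $U^{\ell+1}=U$ for $t\le T$. The divergence constraints therefore hold for all $t$.

Write $\cN$ and $\tilde\cN$ for the norms $\cN_m$ of $U^{\ell+1}$ and $U^\ell$ at a time $t\in[T,T+t_*]$. Assume inductively that $\tilde\cN\le\delta$ on this interval. By Proposition \ref{P:tr} and \eqref{mest}, the current has $m$ time derivatives in $L^2$. Hence $A_m(U^{\ell+1})<\infty$, and Proposition \ref{P:frozen} applies. The new fields are Lipschitz by Lemma \ref{L:sob}, since $\mathfrak m$, and therefore $\nabla\varphi$, is bounded.

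The energy estimate for Maxwell's equations, started at a suitable time in $(T-1,T)$, gives
\[
\sup_{T\le s\le t}\|\partial_t^iu^{\ell+1}(s)\|\lesssim\delta_T+\cN+\tilde\cN\qquad(i\le m).
\]
The norm $X_m$ also contains a supremum in time. Splitting the time integrals at $T$, we find
\[
A_m(U^{\ell+1})+\big\||f^\ell|_m\big\|_t\lesssim\delta_T+t_*^{1/2}(\cN+\tilde\cN).
\]
By Lemma \ref{L:K}, $\cK_m(f^\ell)\le\eta\tilde\cN+C_{\kappa,\eta}\||f^\ell|_m\|_t$. Choose $\eta$ and then $t_*$ small. Then \eqref{LY} yields
\[
\cN_m^*(U^{\ell+1})\le\tfrac78\cN_m^*(U^\ell)+C_\kappa\delta_T .
\]
Thus $\cN_m(U^\ell)\le C_1\delta_T$ for all $\ell$, and the induction closes if $\delta_1$ is small.

\emph{Step 2. Convergence.} Let $(h^\ell,z^\ell)=U^{\ell+1}-U^\ell$, which vanishes for $t\le T$. Then $h^\ell=\theta\sqrt\mu\,\Pi h^{\ell-1}$ on $\gamma_-$, and
\[
(\cT_{u^\ell}+\varrho\nu)h^\ell=S[U^\ell]-S[U^{\ell-1}]-(G^\ell-G^{\ell-1})\cdot\nabla_vf^\ell .
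\]
Use \eqref{Gbar}, the boundedness of $K$, and the bound for $\jv^3\nabla_vf^\ell$ in $L^\infty$. The norm $\|\cdot\|_t$ of the right-hand side is
\[
\lesssim\|h^{\ell-1}\|_t+\|z^{\ell-1}\|_t+\delta\|\jv h^{\ell-1}\|_t
\lesssim(t_*^{1/2}+\delta)\Big(X^\circ(h^{\ell-1})+\sup_{s\le t}\|z^{\ell-1}(s)\|\Big).
\]
The energy estimate for Maxwell's equations gives
\[
\sup_{s\le t}\|z^\ell(s)\|\lesssim t_*^{1/2}\big(\|h^\ell\|_t+\|h^{\ell-1}\|_t+\|z^{\ell-1}\|_t\big).
\]
By Remark \ref{R:zero}, the three quantities $\sup_s\|z^\ell(s)\|$, $[\Pi h^\ell]_0$ and $X^\circ(h^\ell)$ satisfy \eqref{tri}. Here the tilde refers to $\ell-1$, and $\mathfrak b$ is $t_*^{1/2}+\delta$ times the sum of all six quantities. So a weighted sum of the three contracts when $t_*$ and $\delta$ are small. The limit of $U^\ell$ satisfies $\cN_m\le C_1\delta_T$ by lower semicontinuity. It is a fixed point of \eqref{frozen}, and hence a solution.

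\emph{Step 3. Uniqueness.} Let $U'$ be another solution which agrees with $U$ up to some time. By continuity, $\|\jv^3f'\|_\infty+\|u'\|_\infty$ remains small for a short time afterwards. Write the equation for $f'-f$ with the operator $\cT_{u'}$, so that $\nabla_v$ falls only on $f$. The estimates of Step 2 then apply, with the same difference on both sides. They show that $U'=U$ for a short further time, and hence throughout.

\emph{Step 4. Positivity.} Let $h=\max(-F,0)/\sqrt M$ for $t\ge0$, and $h=0$ for $t<0$. The gain operator is positive and $|F|/\sqrt M\le\sqrt M+|f|$. Along characteristics we therefore have
\[
(\cT+\varrho\nu)h\le\varrho K_2h+C\big(\oG(f,h)+\oG(h,f)+|E||v|h\big),\qquad h\le\theta\sqrt\mu\,\Pi h\ \text{ on }\gamma_- .
\]
Let $h'$ solve the linear problem with these right-hand sides as source and incoming datum. Then $0\le h\le h'$. The source has norm $\lesssim\|h'\|_t+\delta\|\jv h'\|_t$, and $[\Pi h]_0\le[\Pi h']_0$. As in Step 2, Remark \ref{R:zero} gives $h'=0$ on successive short intervals.
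\end{proof}

\section{Global Existence and Polynomial Decay}

In this section $U$ solves the VMB system on $(-\infty,T]$, and
\[
\delta=\delta(T):=\eps+\sup_{t\le T}\big(\cN_m(t)+(1+t_+)^rA_0(t)\big)
\]
is small. If $\theta=1$, then $J_f\cdot n=0$ on the wall, so $\int_\Omega\rho_f=0$ at all times. Define
\begin{gather*}
D(h)=\|\nu^{1/2}(\mathbf I-\mathbf P)h\|^2+\int_{\gamma_+}|h-\theta\sqrt\mu\,\Pi h|^2\,v\cdot n\dd S_x\dd v,\\
\cD_k(t)=\sum_{i\le k}\big\|D(\partial_t^if)^{1/2}\big\|_t,\qquad
\mathcal R(t)=\eps(t)+\sum_{i\le3}\|\partial_t^i(N-G\cdot\nabla_vf)\|_t .
\end{gather*}
Clearly $\cD_k+A_k\lesssim\cN_k$ for $k\ge24$. The interpolation inequality for Hilbert-valued functions on a half-line gives
\begin{equation}\label{interp}
A_k\lesssim A_0^{1-k/m}A_m^{k/m},\qquad \cD_k\lesssim\cD_0^{1-k/m}\cD_m^{k/m}\qquad(0\le k\le m).
\end{equation}

The dissipation controls the fields only with a loss of derivatives, which we can afford. The proof of the next lemma adapts the test function method of \cite{EGKM}.

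\begin{lemma}\label{L:coer}
We have $A_0\lesssim(\cD_3+\mathcal R)^{1/3}(\cN_{24}+\mathcal R)^{2/3}$.
\end{lemma}

\begin{proof}
We work at a fixed time $s$, and put
\[
\mathfrak d_j=\eps(s)+\sum_{i\le j}\big(D(\partial_t^if)^{1/2}+\|\partial_t^i(N-G\cdot\nabla_vf)\|\big).
\]
Write $\mathbf Pf=\mathsf h\sqrt M$ with $\mathsf h=\mathsf a+\mathsf b\cdot v+\frac12\mathsf c(|v|^2-5)$. Then $\rho_f=\varrho(\mathsf a-\mathsf c)$ and $J_f=\varrho\mathsf b$.

Let $\psi$ be a polynomial in $v$ of degree at most three, with coefficients in $H^1(\Omega)$. Multiply \eqref{kin} by $\psi\mu/\sqrt M$ and integrate. Since $\cT_0M=0$,
\begin{equation}\label{weak}
\iint\mu\Big[\psi\big(\partial_t\mathsf h+E_\kappa\cdot\nabla_v\mathsf h-E\cdot v\big)-\mathsf h\,v\cdot\nabla_x\psi\Big]
+\theta\int_{\partial\Omega}\frac{\Pi f}{\sqrt{1+\kappa}}\int_{\R^3}\mu\psi\,v\cdot n
=O(\mathfrak d_1\|\psi\|_{H^1}).
\end{equation}

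(1). \emph{The estimate of $\mathsf c$ and $\mathsf b$.} Take $\psi=(\Psi\cdot v)(|v|^2-5)$ with a vector field $\Psi\in H^1$. Then $\psi$ is orthogonal to $1,v,|v|^2$ in $L^2(\mu\dd v)$, and the left-hand side of \eqref{weak} equals $-5\int\mathsf c\dv\Psi$. Solving $\dv\Psi=\mathsf c$ gives $\|\mathsf c\|\lesssim\mathfrak d_1$.

Next take $\psi=v\cdot\Psi v$, with a symmetric trace-free matrix $\Psi\in H^1$. The same orthogonality holds, and the left-hand side equals $-2\int\mathsf b\cdot\dv\Psi$. Let $V$ solve $\Delta V+\frac13\nabla\dv V=\mathsf b\mathbf 1_\Omega$ in a ball containing $\overline\Omega$, with zero boundary values. The matrix $\Psi=\nabla V+\nabla V^{\mathsf T}-\frac23(\dv V)\mathrm{Id}$ satisfies $\dv\Psi=\mathsf b$ in $\Omega$ and $\|\Psi\|_{H^1}\lesssim\|\mathsf b\|$. Thus $\|\mathsf b\|\lesssim\mathfrak d_1$. Differentiating the equation in time, we also get $\|\partial_t\mathsf b\|\lesssim\mathfrak d_2$.

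(2). \emph{The estimate of $\curl E$.} The choice $\psi=\Psi\cdot v$ now gives
\begin{equation}\label{mom}
\Big|\int_\Omega(\mathsf a\dv\Psi+E\cdot\Psi)\Big|\lesssim\mathfrak d_2\|\Psi\|_{H^1}.
\end{equation}
This holds for all $\Psi\in H^1$ if $\theta=0$, and for all $\Psi\in H^1_0$ if $\theta=1$. Taking for $\Psi$ the curl of an $H^2_0$ field, we get $\|\curl E\|_{H^{-2}}\lesssim\mathfrak d_2$. By interpolation,
\[
\|\curl E\|\lesssim\mathfrak d_2^{1/3}\|\partial_tB-R_B\|_{H^1}^{2/3}.
\]

(3). \emph{The estimate of $\mathsf a$, $E$ and $B$.} Let $\varphi\in H^1_0$ solve $-\Delta\varphi=\rho_f$. By (F3), $\|E+\nabla\varphi\|\lesssim\|\curl E\|$. Put $\Xi=\mathfrak d_2+\|\curl E\|$. Then \eqref{mom} becomes
\[
\Big|\int_\Omega(\mathsf a+\varphi)\dv\Psi\Big|\lesssim\Xi\|\Psi\|_{H^1}.
\]
The divergence maps $H^1$ onto $L^2$, and $H^1_0$ onto the functions of mean zero. Hence $\|\mathsf a+\varphi-\theta\alpha\|\lesssim\Xi$ for some constant $\alpha$. Since $\theta\int\rho_f=0$,
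\[
\int\varrho\,\mathsf a(\mathsf a-\mathsf c)+\|\nabla\varphi\|^2=\int\rho_f(\mathsf a+\varphi-\theta\alpha)\lesssim\Xi\,(\|\mathsf a\|+\|\mathsf c\|).
\]
It follows that $\|\mathsf a\|+\|E\|\lesssim\Xi$. The same argument applies to $\partial_tU$, with $\mathfrak d_3$ in place of $\mathfrak d_2$. By (F3) and Amp\`ere's law, $\|B\|\lesssim\|\partial_tE\|+\|\mathsf b\|+\eps(s)$.

Finally, $\|(\mathbf I-\mathbf P)f\|\lesssim D(f)^{1/4}\|\jv^{3/2}f\|^{1/2}$. Integrate all these bounds in $s$, and use H\"older's inequality and $\cD_3\lesssim\cN_{24}$.
\end{proof}

\begin{proposition}\label{P:boot}
There are $\delta_2,C_2>0$, depending on $\kappa$ but not on $T$, such that $\delta(T)\le\delta_2$ implies $\delta(T)\le C_2\eps$.
\end{proposition}

\begin{proof}
Proposition \ref{P:time} and \eqref{interp} give
\begin{equation}\label{low}
\cN_k(t)\lesssim A_0^{1-k/m}A_m^{k/m}+\eps(t)\lesssim\delta\,(1+t_+)^{-r(1-k/m)}\qquad(24\le k\le m).
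\end{equation}

\emph{Step 1. The highest order.} For $i\le m$ let $N_i=\partial_t^iN-[\partial_t^i,G\cdot\nabla_v]f$. Apply $\partial_t^i$ to the system and take the $L^2$ product with $\partial_t^iU$. This is justified by (F2) and by the unitarity of the Maxwell group. The terms $\int\partial_t^iE\cdot\partial_t^iJ_f$ cancel. If $\theta=1$, the net flux through the wall is exactly the boundary term in $D$. If $\theta=0$, the incoming flux is $O(\eps(t)^2)$. Thus
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\|\partial_t^iU\|^2+cD(\partial_t^if)\lesssim\|\partial_t^iU\|\big(\|N_i\|+\eps(t)\big)+\eps(t)^2 .
\end{equation}
In each product in $N_i$, one factor carries at most $m/2$ time derivatives. We put that factor in $L^\infty$, with the weight $\jv^3$ if it involves $f$ or $\nabla_vf$. It is controlled by $\cN_{m'}$, where $m'=m/2+5$. The other factor is controlled in $L^2$ by $\cN_m$. Here we use \eqref{Gbar}, \eqref{Xlow}, and the bound $\jv|\nabla_v\partial_t^bf|\lesssim\beta^{-1}|f|_m$ for $b<m$. Since $1-m'/m\ge\frac13$, estimate \eqref{low} gives
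\[
\int_{t-1}^t\|N_i\|\dd s\lesssim\cN_{m'}(t)\cN_m(t)\lesssim\delta^2(1+t_+)^{-r/3}.
\]
This is summable over unit intervals, because $r\ge4$. So \eqref{energy} gives $\|\partial_t^iU(t)\|\lesssim\delta'$, where $\delta'=\eps+\delta^2$. By Proposition \ref{P:time},
\begin{equation}\label{top}
\sup_{t\le T}\cN_m(t)\lesssim\delta' .
\end{equation}

\emph{Step 2. Decay.} For $t\ge0$ put
\[
a=A_0/\delta',\qquad \mathfrak d=\cD_0/\delta',\qquad z=(1+t)^{-3r/2}.
\]
All three are $\lesssim1$ by \eqref{top}. On each interval $[s-1,s]$, the $L^2$ norms of the quadratic terms in $\mathcal R$, and of $N$, are $\lesssim\cN_{24}(s)^2$. By \eqref{low}, it follows that $\mathcal R(t)+\|N\|_t\lesssim\delta'z$. Lemma \ref{L:coer}, \eqref{interp}, \eqref{top} and the first inequality in \eqref{low} now give
\[
a^3\lesssim\big(\mathfrak d^{1-3/m}+z\big)\big(a^{1-24/m}+z\big)^2 .
\]
If $a\ge z$, this implies $a^{1+48/m}\lesssim(\mathfrak d+z)^{1-3/m}$. Hence, whether or not $a\ge z$,
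\[
a^{1+\vartheta}\lesssim\mathfrak d+z,\qquad \vartheta=\frac{51}{m-3}.
\]
Multiply \eqref{energy} with $i=0$, at time $s$, by $e^{2\lambda(s-t)}$ and integrate over $s\le t$. The first term becomes $\frac{\mathrm d}{\mathrm dt}A_0^2$. We obtain
\[
\frac{\mathrm d}{\mathrm dt}a^2\le-c\,\mathfrak d^2+C_\kappa(az+z^2)\le-C_\kappa^{-1}a^{2+2\vartheta}+C_\kappa(az+z^2).
\]
Since $m=110r$, we have $2r\vartheta\le1\le r/2$. Therefore $C_3(1+t)^{-r}$ is a strict supersolution of this inequality when $C_3$ is large, and it exceeds $a$ at $t=0$. Thus $A_0(t)\lesssim\delta'(1+t)^{-r}$.

Together with \eqref{top}, this proves that $\delta\lesssim\eps+\delta^2$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function constructed at the beginning of Section 3 is a solution on $(-\infty,0]$ with $\delta(0)\lesssim\eps$. If $\eps_0$ is small, Proposition \ref{P:boot} gives $\delta(0)\le C_2\eps$.

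Suppose that the solution exists up to time $T$, with $\delta(T)\le C_2\eps$. Theorem \ref{T:loc} extends it to $T+t_*$, with $\cN_m\le C_1C_2\eps$. The function $T'\mapsto\sup_{t\le T'}(1+t_+)^rA_0(t)$ is continuous. As long as it is at most $2C_2\eps$, we have $\delta(T')\le\delta_2$, and Proposition \ref{P:boot} shows that it is in fact at most $C_2\eps$. Hence $\delta(T+t_*)\le C_2\eps$. By induction the solution is global, and $\delta(T)\le C_2\eps$ for all $T$.

Since $24r/m<1$, estimate \eqref{low} with $k=24$ gives $\cN_{24}(t)\lesssim\eps(1+t)^{1-r}$. This contains the bound for $f$ in \eqref{decay}. The bound for $(E,B)$ follows from Lemma \ref{L:sob} and \eqref{max}. Uniqueness and positivity were proved in Theorem \ref{T:loc}.
\end{proof}

\end{document}
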